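\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{{\mathsf T}}
\DeclareMathOperator{\Tr}{\mathsf{Tr}}
\DeclareMathOperator{\opt}{\mathsf{OPT}}
\DeclareMathOperator{\sdp}{\mathsf{SDP}}
\DeclareMathOperator{\spn}{span}

\title{Tight Approximation of\\ Robust Principal Component Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximation thresholds of $L_1$-PCA and $R_1$-PCA, the two robust versions of Principal Component Analysis that Naor, Regev, and Vidick reduced to the non-commutative Grothendieck problem. With $k$ components, the threshold of $L_1$-PCA is $\sqrt{2/\pi}$ for every $k$, and that of $R_1$-PCA is
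\[
\gamma_k=\sqrt{\frac2k}\;\frac{\Gamma((k+1)/2)}{\Gamma(k/2)}=1-\frac1{4k}+O(k^{-2}).
\]
A semidefinite program achieves these ratios, and any constant improvement is NP-hard. This answers a question of Bri\"et, Regev, and Saket, and improves on the ratio $1/(2\sqrt2)$ known for general $k$. The algorithms come from a sharp rounding theorem which says that orthogonality costs less than half a dimension: if $0\preceq P\preceq I$ has trace at most $k-1/2$, then some random orthogonal projection $\Pi$ of rank $k$ satisfies $\Exp\|\Pi a\|_2\ge\sqrt{a^\T Pa}$ for every vector $a$.
\end{abstract}

\section{Introduction}

One of the results of Grothendieck's r\'esum\'e~\cite{Gro53}, now called the \emph{little} Grothendieck inequality, says that the norm of an operator from a real Hilbert space to $L_1$ is within a factor $\sqrt{2/\pi}$ of the value of a semidefinite program. In statistical terms this norm measures the best single direction for a data set, when a direction is scored by the sum of the absolute values of the projections of the data. In this paper we treat the same problem with $k$ orthogonal directions.

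Let $a_1,\dots,a_N\in\R^n$, let $1\le k\le n$, and let $1\le p\le2$. We are asked to find or approximate
\begin{equation}\label{eq:opt}
\opt_{k,p}=\max\Big\{\sum_{i=1}^N\|Ya_i\|_p\;:\;Y\in\R^{k\times n},\ YY^\T=I\Big\}.
\end{equation}
Classical Principal Component Analysis (PCA) maximizes $\sum_i\|Ya_i\|_2^2$ and is an eigenvalue problem. The objective~\eqref{eq:opt} gives less weight to outliers. The case $p=1$ is known as \emph{$L_1$-PCA}~\cite{Kwak08}. For $p=2$ the objective depends only on the row space of $Y$; this is \emph{$R_1$-PCA}, which goes back to~\cite{DZHZ06} and which we take in the maximization form studied in~\cite{NRV14}. For $k=1$ the exponent $p$ plays no role, and we write $\opt_1$. This is the real Little Grothendieck problem.

The natural relaxation replaces the projection $Y^\T Y$ by a point in the convex hull of all rank-$k$ projections. For a real number $t\ge0$ put
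\begin{equation}\label{eq:sdp}
\sdp_t=\max\Big\{\sum_{i=1}^N\sqrt{a_i^\T Pa_i}\;:\;0\preceq P\preceq I,\ \Tr P\le t\Big\}.
\end{equation}
This is a semidefinite program, and $\|z\|_p\le k^{1/p-1/2}\|z\|_2$ on $\R^k$ gives
\begin{equation}\label{eq:upper}
\opt_{k,p}\le k^{1/p-1/2}\sdp_k .
\end{equation}

\paragraph{Approximation algorithms.}
For $k=1$, Nesterov's algorithm~\cite{Nes98} has ratio $\sqrt{2/\pi}$; McCoy and Tropp~\cite{MT11} applied it to robust PCA. For general $k$, So~\cite{So11} obtained a logarithmic approximation. Naor, Regev, and Vidick~\cite{NRV14} gave the first constant-factor algorithms for $L_1$-PCA and $R_1$-PCA. They wrote both as instances of the real non-commutative Grothendieck problem (NCG), for which their ratio is $1/(2\sqrt2)\approx0.354$. We know of no better guarantee for general $k$. Exact algorithms for $L_1$-PCA run in polynomial time when both $n$ and $k$ are fixed~\cite{MKP14}.

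Two neighbouring lines of work should be mentioned. Bri\"et, de Oliveira Filho, and Vallentin~\cite{BOV10} found the ratio $\gamma_k^2$ for the positive semidefinite Grothendieck problem over unit vectors in $\R^k$, and Bandeira, Kennedy, and Singer~\cite{BKS16} extended this to variables with orthonormal rows. There the objective is a convex quadratic form, and Gaussian rounding followed by normalization is analyzed directly. Tantipongpipat et al.~\cite{TSSMV19} maximize concave objectives over the feasible set of~\eqref{eq:sdp} and show that there are optimal solutions of low rank. That rank may exceed $k$ by an amount of order $\sqrt N$.

\paragraph{Hardness of approximation.}
Bri\"et, Regev, and Saket~\cite{BRS17} proved that it is NP-hard to approximate the NCG beyond the ratio $1/2$. Building on~\cite{GRSW16}, they also showed that Nesterov's ratio for $k=1$ cannot be improved unless $\mathrm P=\mathrm{NP}$, which Khot and Naor~\cite{KN09} had shown under the Unique Games Conjecture. They asked what hardness of approximation holds for the applications of the NCG, naming robust PCA and the Procrustes problem. (For the exact complexity of the unbalanced Procrustes problem, see the recent paper of Shu~\cite{Shu26}.)

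\paragraph{Our result.}
We settle the question for robust PCA, for every number of components. Let $g$ be a standard Gaussian vector in $\R^k$, and define
\[
\mu_k=\Exp\|g\|_2=\sqrt2\,\frac{\Gamma((k+1)/2)}{\Gamma(k/2)},\qquad
\gamma_k=\frac{\mu_k}{\sqrt k},\qquad
\kappa_{k,p}=\frac{\Exp\|g\|_p}{k^{1/p}} .
\]
Thus $\kappa_{k,1}=\sqrt{2/\pi}\approx0.798$ for all $k$, and $\kappa_{k,2}=\gamma_k$. For example, $\gamma_2\approx0.886$ and $\gamma_3\approx0.921$.

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $1\le p\le2$.
\begin{itemize}
\item[(a)] For every instance,
\[
\kappa_{k,p}\,k^{1/p-1/2}\sdp_k\le\opt_{k,p}\le k^{1/p-1/2}\sdp_k .
\]
A feasible $Y$ whose expected value is at least the left-hand side can be sampled in time polynomial in the size of the input, which may include $k$.
\item[(b)] For fixed $k$, $p$, and $\eps>0$, it is NP-hard to approximate $\opt_{k,p}$ to within a factor greater than $\kappa_{k,p}+\eps$.
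\end{itemize}
\end{theorem}

So both problems are considerably easier than the NCG, and they behave differently as $k$ grows. The threshold of $L_1$-PCA does not move, while that of $R_1$-PCA tends to $1$.

Part~(b) is a short reduction from the case $k=1$ in~\cite{BRS17}. The main work is part~(a), which follows from a statement about projections alone. We will see that $\mu_k^2>k-1/2$.

\begin{theorem}\label{thm:round}
Let $1\le k\le n$, and let $P$ be a real symmetric $n\times n$ matrix with $0\preceq P\preceq I$ and $\Tr P\le\mu_k^2$.
\begin{itemize}
\item[(a)] There is a random orthogonal projection $\Pi$ of rank $k$ such that
\[
\Exp\|\Pi a\|_2\ge\sqrt{a^\T Pa}\qquad\text{for all }a\in\R^n .
\]
\item[(b)] Given $P$ and $a_1,\dots,a_N$, one can sample in polynomial time an orthogonal projection $\Pi$ of rank $k$ with $\Exp\sum_i\|\Pi a_i\|_2\ge\sum_i\sqrt{a_i^\T Pa_i}$.
\end{itemize}
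\end{theorem}

The condition $P\preceq I$ is necessary for~(a), and $\mu_k^2$ cannot be replaced by any larger number independent of $n$ (Proposition~\ref{prop:tight}). For $R_1$-PCA we obtain
\[
\sdp_{k-1/2}\;\le\;\opt_{k,2}\;\le\;\sdp_k .
\]

\paragraph{Techniques.}
Let $P$ be feasible for $\sdp_k$ and let $G$ be a $k\times n$ standard Gaussian matrix. Then $Y=GP^{1/2}/\sqrt k$ satisfies $\Exp\|Ya\|_2=\gamma_k\sqrt{a^\T Pa}$, which is the value we want. Its rows are not orthonormal, however. For $k=1$ this is repaired by dividing by a scalar. For larger $k$ one must apply a matrix that depends on $G$, and this distorts different points by different amounts.

A second idea is to look for a random projection with mean $P$. This cannot give Theorem~\ref{thm:round}(a). Suppose $P$ is the identity on the first $k-1$ coordinates and spreads the remaining unit of trace evenly over many others. A rank-$k$ projection with mean $P$ must keep those $k-1$ coordinates, which leaves a single line for the rest. A typical vector supported on the rest then loses a factor close to $\sqrt{2/\pi}$, however large $k$ is.

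We instead build the subspace by two kinds of steps. One adjoins an eigenvector of $P$. The other passes to a uniformly random subspace of the current subspace. The effect of each step on expected lengths is explicit, so choosing the steps becomes a dynamic program over a vector of $n$ numbers. The difficulty is that dimensions are integers, while the ideal dimension at which to adjoin an eigenvector usually is not. Since the theorem is sharp, we cannot afford a loss here. Our main observation (Lemma~\ref{lem:flat}) is that one of the two neighbouring integers always works. The identity $\mu_m\mu_{m+1}=m$ makes our two error bounds nonnegative multiples of $\Delta$ and of $-\Delta$, for one and the same number $\Delta$.

\paragraph{Open questions.}
Bri\"et, Regev, and Saket also asked whether the threshold of the real and Hermitian NCG equals $1/2$. We do not resolve this. Our methods use the special form of~\eqref{eq:opt} and do not improve the ratio for general bilinear forms. We also do not know the exact thresholds for $k\ge2$ when the objective is $\sum_i\|Ya_i\|_2^q$ with $1<q<2$, or over the complex numbers. In both cases the identity above is not available.

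\paragraph{Outline.}
Section~\ref{sec:prelim} collects facts about Gaussian norms and random subspaces. Section~\ref{sec:hard} proves Theorem~\ref{thm:main}(b). Section~\ref{sec:warm} derives Theorem~\ref{thm:main}(a) from Theorem~\ref{thm:round} and shows that the constants are optimal. Section~\ref{sec:round} proves Theorem~\ref{thm:round}. Section~\ref{sec:kyfan} restates the result as an extension of the little Grothendieck inequality.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
All spaces are real, and $\|\cdot\|$ without a subscript is the Euclidean norm. We write $\Pi_V$ for the orthogonal projection onto a subspace $V$, and $c\circ b$ for the entrywise product of two vectors. We set $\mu_0=0$.

We describe algorithms in exact arithmetic. Solving~\eqref{eq:sdp}, diagonalizing a matrix, and sampling from the orthogonal group can all be done in polynomial time up to an arbitrarily small error, which we suppress. The value of a feasible solution never exceeds the optimum. Hence an expected ratio $\kappa$ gives ratio at least $\kappa-\eps$ with probability at least $\eps$, and repetition makes this probability close to $1$.

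\paragraph{Gaussian norms and random subspaces.}
The sequence $\mu_m$ is strictly increasing, $\mu_1=\sqrt{2/\pi}<1$, and $\mu_m^2\le m$. The recurrence of the Gamma function gives
\begin{equation}\label{eq:wallis}
\mu_m\mu_{m+1}=m\qquad(m\ge0).
\end{equation}
In particular $\mu_{m+1}^2>m$. We also need the following bound of Wallis type, which we prove for completeness.

\begin{lemma}\label{lem:mu}
For all $m\ge0$ we have $\mu_m^2>m-1/2$ and $\mu_{m+1}^2\le\mu_m^2+1$.
\end{lemma}

\begin{proof}
The case $m=0$ is clear. For $m\ge1$ let $\phi(m)=\sqrt{m^2+1/4}-1/2$, so that $\phi(m)(\phi(m)+1)=m^2$. It is enough to show $\mu_m^2\ge\phi(m)$. This implies the first claim, and by~\eqref{eq:wallis} it gives $\mu_{m+1}^2=m^2/\mu_m^2\le\phi(m)+1\le\mu_m^2+1$.

Put $A=\sqrt{m^2+1/4}$, $B=\sqrt{(m+2)^2+1/4}$, and $D=AB-m(m+2)-1/4$. By Cauchy--Schwarz, $D\ge0$. Also $(B-A)^2=4-2D$, so $D\le 2$ and $(B-A)/2=\sqrt{1-D/2}\ge1-D/2$. Therefore
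\[
\phi(m+2)\big(\phi(m)+1\big)=AB+\frac{B-A}2-\frac14\ge m(m+2)+D+1-\frac D2\ge(m+1)^2 .
\]
By~\eqref{eq:wallis} this says that
\[
\frac{\phi(m+2)}{\phi(m)}\ge\frac{(m+1)^2}{m^2}=\frac{\mu_{m+2}^2}{\mu_m^2}.
\]
So the ratio $\mu_m^2/\phi(m)$ does not increase along $m,m+2,m+4,\dots$. It tends to $1$, because $m-1<\mu_m^2\le m$. Hence it is always at least $1$.
\end{proof}

\begin{lemma}\label{lem:haar}
Let $z\in\R^d$.
\begin{itemize}
\item If $V$ is a uniformly random subspace of $\R^d$ of dimension $m$, then $\Exp\|\Pi_Vz\|=(\mu_m/\mu_d)\|z\|$.
\item If $O$ is a uniformly random $d\times d$ orthogonal matrix and $g$ is a standard Gaussian vector in $\R^d$, then $\Exp\|Oz\|_p=(\Exp\|g\|_p/\mu_d)\|z\|$.
\end{itemize}
\end{lemma}

\begin{proof}
The length of $g$ is independent of its direction $\theta$, which is uniform on the sphere. So $\Exp F(\theta)=\Exp F(g)/\mu_d$ for every seminorm $F$. Apply this to the Euclidean norm of the first $m$ coordinates and to the $\ell_p$ norm.
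\end{proof}

\paragraph{The Little Grothendieck problem.}
The quantity $\opt_1$ is the norm of the operator from $\R^n$ to $\ell_1^N$ whose rows are $a_1,\dots,a_N$. Our starting point for hardness is the following result.

\begin{theorem}[Bri\"et, Regev, and Saket {\cite[Theorem~1.3]{BRS17}}]\label{thm:brs}
For every fixed $\eps>0$, approximating $\opt_1$ to within a factor greater than $\sqrt{2/\pi}+\eps$ is NP-hard.
\end{theorem}

\section{Hardness for any number of components}\label{sec:hard}

Theorem~\ref{thm:main}(b) follows from the next lemma.

\begin{lemma}\label{lem:reduction}
Given $k$ and an instance with $\opt_1=\nu$, one can construct in polynomial time a new instance that satisfies, for all $1\le p\le2$,
\[
\nu\;\le\;k^{-1/p}\opt_{k,p}\;\le\;\frac{\kappa_{k,p}}{\mu_1}\,\nu .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose we can compute $v$ with $(\kappa_{k,p}+\eps)\opt_{k,p}\le v\le\opt_{k,p}$ for the new instance. By the lemma,
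\[
\Big(\mu_1+\frac{\eps\mu_1}{\kappa_{k,p}}\Big)\nu\;\le\;\frac{\mu_1}{\kappa_{k,p}\,k^{1/p}}\,v\;\le\;\nu .
\]
Since $\mu_1=\sqrt{2/\pi}$, this solves the problem of Theorem~\ref{thm:brs}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Take a Sylvester--Hadamard matrix of order $L$ with $k\le L<2k$, and keep its first $k$ columns. The resulting rows $s_1,\dots,s_L\in\{-1,1\}^k$ satisfy $L^{-1}\sum_ls_ls_l^\T=I$. The new instance consists of the points
\[
a'_{i,l}=L^{-1}\,a_i\otimes s_l\in\R^n\otimes\R^k .
\]

\emph{Completeness.} Let $y$ be a unit vector with $\sum_i|\langle y,a_i\rangle|=\nu$. The matrix $Y=y^\T\otimes I_k$ has orthonormal rows and maps $a_i\otimes s_l$ to $\langle y,a_i\rangle s_l$. Its value is $k^{1/p}\nu$.

\emph{Soundness.} View a vector $w\in\R^n\otimes\R^k$ as an $n\times k$ matrix $W$. By the definition of $\nu$ and Cauchy--Schwarz,
\begin{equation}\label{eq:onedir}
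\sum_{i,l}|\langle w,a'_{i,l}\rangle|
=\frac1L\sum_l\sum_i|\langle Ws_l,a_i\rangle|
\le\frac\nu L\sum_l\|Ws_l\|\le\nu\|w\| .
\end{equation}
There is a random vector $\xi\in\R^k$ such that $\|z\|_p=\Exp|\langle\xi,z\rangle|$ for all $z$. For $p=1$, take $k$ times a uniformly random standard basis vector. For $1<p\le2$, take independent symmetric $p$-stable coordinates, scaled to have mean absolute value $1$. If $YY^\T=I$, then~\eqref{eq:onedir} with $w=Y^\T\xi$ gives
\[
\sum_{i,l}\|Ya'_{i,l}\|_p=\Exp\sum_{i,l}|\langle Y^\T\xi,a'_{i,l}\rangle|\le\nu\,\Exp\|\xi\| .
\]
Finally, for a standard Gaussian vector $g$ independent of $\xi$, we have $\Exp\|g\|_p=\Exp|\langle\xi,g\rangle|=\mu_1\Exp\|\xi\|$. So $\Exp\|\xi\|=k^{1/p}\kappa_{k,p}/\mu_1$.
\end{proof}

\section{The rotation-invariant case}\label{sec:warm}

Two parts of the argument need nothing beyond Lemma~\ref{lem:haar}. The first is the passage from projections to general $p$.

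\begin{proof}[Proof of Theorem~\ref{thm:main}(a), assuming Theorem~\ref{thm:round}]
The upper bound is~\eqref{eq:upper}. Let $P$ be optimal for $\sdp_k$. The matrix $\gamma_k^2P$ lies between $0$ and $I$ and has trace at most $\mu_k^2$. Theorem~\ref{thm:round}(b) therefore gives a random rank-$k$ projection $\Pi$ with
\[
\Exp\sum_i\|\Pi a_i\|\ge\gamma_k\sdp_k .
\]
Write $\Pi=Y_0^\T Y_0$ with $Y_0Y_0^\T=I$. Output $Y=OY_0$, where $O$ is an independent uniformly random $k\times k$ orthogonal matrix. By Lemma~\ref{lem:haar},
\[
\Exp\sum_i\|Ya_i\|_p=\frac{\Exp\|g\|_p}{\mu_k}\,\Exp\sum_i\|\Pi a_i\|
\ge\frac{\Exp\|g\|_p}{\sqrt k}\,\sdp_k=\kappa_{k,p}\,k^{1/p-1/2}\sdp_k .\qedhere
\]
\end{proof}

The second is the case $P=(t/n)I$. For $t\le\mu_k^2$, a uniformly random $k$-dimensional subspace proves Theorem~\ref{thm:round}(a) for this $P$, because $\mu_k/\mu_n\ge\mu_k/\sqrt n$. The same example shows that our constants are optimal.

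\begin{proposition}\label{prop:tight}
Fix $k$ and $p$. If $t>\mu_k^2$ and $n$ is large enough, then the conclusion of Theorem~\ref{thm:round}(a) fails for $P=(t/n)I$. Moreover, the infimum over all instances of $\opt_{k,p}/(k^{1/p-1/2}\sdp_k)$ equals $\kappa_{k,p}$.
\end{proposition}

\begin{proof}
Let $\theta$ be uniform on the unit sphere of $\R^n$. Every rank-$k$ projection has $\Exp\|\Pi\theta\|=\mu_k/\mu_n$. The conclusion of Theorem~\ref{thm:round}(a) would thus force $t\le\mu_k^2\,n/\mu_n^2$, and $n/\mu_n^2\to1$.

Similarly, every feasible $Y$ has $\Exp\|Y\theta\|_p=k^{1/p}\kappa_{k,p}/\mu_n$. Take $N$ independent copies of $\theta$ as the data. The feasible set is compact and the objective is Lipschitz, so almost surely $\opt_{k,p}/N\to k^{1/p}\kappa_{k,p}/\mu_n$ as $N\to\infty$. The matrix $P=(k/n)I$ shows that $\sdp_k\ge N\sqrt{k/n}$. Letting $n\to\infty$ shows that the infimum is at most $\kappa_{k,p}$. The reverse inequality is Theorem~\ref{thm:main}(a).
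\end{proof}

\section{The general case}\label{sec:round}

We now prove Theorem~\ref{thm:round}. Call a vector $c\in\R^n$ with nonnegative entries \emph{$m$-realizable} if there is a random subspace $V\subseteq\R^n$ of dimension at most $m$ such that
\begin{equation}\label{eq:realizable}
\Exp\|\Pi_Vb\|\ge\|c\circ b\|\qquad\text{for all }b\in\R^n .
\end{equation}
We will show that every nonnegative vector in the intersection of the unit cube with the Euclidean ball of radius $\mu_m$ is $m$-realizable. It is convenient to work with the support function of this set. For $x$ with nonnegative entries, let
\[
h_m(x)=\max\big\{\langle c,x\rangle\;:\;0\le c_j\le1\text{ for all }j,\ \|c\|\le\mu_m\big\}.
\]

\begin{lemma}\label{lem:main}
For $1\le k\le n$ there is a finite set $C$ of $k$-realizable vectors in $\R^n$ with the following property. Given $x\in\R^n$ with nonnegative entries, one can find in polynomial time a vector $c\in C$ with $\langle c,x\rangle\ge h_k(x)$, and sample a subspace of dimension at most $k$ that satisfies~\eqref{eq:realizable} for this $c$.
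\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Work in an orthonormal eigenbasis of $P$, and let $u$ be the vector of square roots of the eigenvalues. Then $\sqrt{a^\T Pa}=\|u\circ a\|$. By hypothesis $0\le u_j\le1$ and $\|u\|\le\mu_k$, so
\begin{equation}\label{eq:ux}
h_k(x)\ge\langle u,x\rangle\qquad\text{whenever $x$ has nonnegative entries.}
\end{equation}
Enlarging a subspace does not shorten any projection. It is therefore enough to produce subspaces of dimension at most $k$.

For~(b), discard the points with $u\circ a_i=0$, and set
\[
x_j=u_j\sum_i\frac{a_i(j)^2}{\|u\circ a_i\|},
\]
where $a_i(j)$ is the $j$th coordinate of $a_i$. Let $c$ and $V$ be given by Lemma~\ref{lem:main}. By~\eqref{eq:realizable}, Cauchy--Schwarz, and~\eqref{eq:ux},
\[
\Exp\sum_i\|\Pi_Va_i\|\ge\sum_i\|c\circ a_i\|
\ge\sum_i\frac{\langle c\circ a_i,\,u\circ a_i\rangle}{\|u\circ a_i\|}
=\langle c,x\rangle\ge\langle u,x\rangle=\sum_i\|u\circ a_i\| .
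\]

For~(a), Lemma~\ref{lem:main} and~\eqref{eq:ux} give $\max_{c\in C}\langle c-u,x\rangle\ge0$ for every probability vector $x$. By the minimax theorem, some convex combination $\bar c=\sum_{c\in C}\alpha_cc$ is at least $u$ in every coordinate. Pick $c$ with probability $\alpha_c$, and then sample a subspace $V$ that realizes it. For every $a$,
\[
\Exp\|\Pi_Va\|\ge\sum_{c\in C}\alpha_c\|c\circ a\|\ge\|\bar c\circ a\|\ge\|u\circ a\| .\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{lem:main}.

\subsection{Building the subspace}

The two steps of the construction act on realizable vectors as follows.

\begin{lemma}\label{lem:steps}
Suppose that $c$ is $m$-realizable.
\begin{itemize}
\item (Adjoining) The vector $(1,c)$, which has one more coordinate, is $(m+1)$-realizable.
\item (Shrinking) For $1\le\ell\le m$, the vector $(\mu_\ell/\mu_m)\,c$ is $\ell$-realizable.
\end{itemize}
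\end{lemma}

\begin{proof}
Let $V$ realize $c$. For the first claim use $\R\oplus V$. The function $t\mapsto\sqrt{\beta^2+t^2}$ is convex and increasing for $t\ge0$. Hence, for every vector $(\beta,b)$,
\[
\Exp\sqrt{\beta^2+\|\Pi_Vb\|^2}\ge\sqrt{\beta^2+\big(\Exp\|\Pi_Vb\|\big)^2}\ge\sqrt{\beta^2+\|c\circ b\|^2}.
\]
For the second claim, let $W=V$ if $\dim V\le\ell$. Otherwise let $W$ be a uniformly random $\ell$-dimensional subspace of $V$. We have $\Pi_W=\Pi_W\Pi_V$ and $\dim V\le m$. In either case, Lemma~\ref{lem:haar} and the monotonicity of $\mu$ give
\[
\Exp\big[\|\Pi_Wb\|\bigm|V\big]\ge(\mu_\ell/\mu_m)\|\Pi_Vb\| .\qedhere
\]
\end{proof}

Call a vector \emph{sorted} if it has at most $n$ entries and they are nonnegative and nonincreasing. The empty vector is allowed, and we take its norm and its first entry to be $0$. We write $x^{(r)}$ for the vector $x$ with its first $r$ entries removed.

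For sorted $x$ and $0\le m\le n+1$, define $\Psi_m(x)=0$ if $m=0$ or $x$ is empty. Otherwise define
\begin{equation}\label{eq:dp}
\Psi_m(x)=\max_{m\le j\le n+1}\ \frac{\mu_m}{\mu_j}\Big(x_1+\Psi_{j-1}\big(x^{(1)}\big)\Big).
\end{equation}
The term with index $j$ corresponds to a plan for building a subspace. First build one of dimension at most $j-1$ on the remaining coordinates. Then adjoin the first coordinate, and shrink from $j$ to $m$.

By Lemma~\ref{lem:steps} and induction on the length of $x$, we have $\Psi_m(x)=\langle c,x\rangle$ for an $m$-realizable vector $c$. Namely, $c=0$ in the base cases, and otherwise $c=(\mu_m/\mu_j)(1,c')$, where $j$ attains the maximum and $c'$ is the vector for $\Psi_{j-1}(x^{(1)})$. The $O(n^2)$ values $\Psi_m(x^{(r)})$ can be tabulated in polynomial time, and the subspace is sampled by following the maximizing indices.

The recursion gives two inequalities, which are all that we will use. For nonempty $x$ and $1\le m\le j\le n+1$,
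\begin{align}
\Psi_m(x)&\ge x_1+\Psi_{m-1}\big(x^{(1)}\big),\label{eq:peel}\\
\Psi_m(x)/\mu_m&\ge\Psi_j(x)/\mu_j .\label{eq:mono}
\end{align}

\subsection{Vectors with no large coordinate}

Call a sorted vector $x$ \emph{$m$-flat} if $\mu_mx_1\le\|x\|$. For $x\neq0$ this says that $\mu_mx/\|x\|$ lies in the unit cube. Every sorted vector is $1$-flat, since $\mu_1<1$. An $(m+1)$-flat vector is also $m$-flat.

\begin{lemma}\label{lem:flat}
Let $0\le m\le n+1$. If $x$ is $m$-flat, then $\Psi_m(x)\ge\mu_m\|x\|$.
\end{lemma}

\begin{proof}
We use induction on the length $d$ of $x$, for all $m$ at once. The claim is trivial if $m=0$ or $\|x\|=0$, so assume otherwise.

Let $j$ be the largest integer such that $x$ is $j$-flat. Then $j\ge m\ge1$. Also $j\le d$, because $\|x\|^2\le dx_1^2$ and $\mu_{d+1}^2>d$. In particular $j+1\le n+1$. Both sides of the claim are homogeneous in $x$, so we may assume that $\|x\|=\mu_j$. Then $x_1\le1$. By~\eqref{eq:mono} it suffices to prove that $\Psi_j(x)\ge\mu_j\|x\|$ or $\Psi_{j+1}(x)\ge\mu_{j+1}\|x\|$. In view of~\eqref{eq:wallis}, our goal is that
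\begin{equation}\label{eq:goal}
\Psi_j(x)\ge\mu_j^2\qquad\text{or}\qquad\Psi_{j+1}(x)\ge j .
\end{equation}

\emph{Removing the large coordinates.}
Let $r\ge1$ be the smallest integer such that $x^{(r)}$ is $(j+1-r)$-flat. Every vector is $1$-flat, so $r\le j$. Put
\[
s=j-r\ge0,\qquad S=x_1+\dots+x_r,\qquad\lambda=\|x^{(r)}\|/\mu_{s+1}.
\]
The shorter vector $x^{(r)}$ is both $(s+1)$-flat and $s$-flat. Apply~\eqref{eq:peel} $r$ times and then use the induction hypothesis. Since $\mu_s\mu_{s+1}=s$, we get
\begin{equation}\label{eq:two}
\begin{aligned}
\Psi_j(x)&\ge S+\mu_s\|x^{(r)}\|=S+s\lambda,\\
\Psi_{j+1}(x)&\ge S+\mu_{s+1}\|x^{(r)}\|=S+\mu_{s+1}^2\lambda .
\end{aligned}
\end{equation}

\emph{A lower bound on $S$.}
The vector $x^{(r-1)}$ is not $(s+2)$-flat. For $r=1$ this is the maximality of $j$, and for $r>1$ it is the minimality of $r$. Together with Lemma~\ref{lem:mu}, this gives
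\[
\|x^{(r)}\|^2<\big(\mu_{s+2}^2-1\big)x_r^2\le\mu_{s+1}^2x_r^2 .
\]
Hence $\lambda\le x_i\le1$ for all $i\le r$, and so $x_i^2\le(1+\lambda)x_i-\lambda$ for these $i$. Their squares sum to $\|x\|^2-\|x^{(r)}\|^2=\mu_j^2-\mu_{s+1}^2\lambda^2$. Therefore
\begin{equation}\label{eq:S}
(1+\lambda)S\ge\mu_j^2-\mu_{s+1}^2\lambda^2+r\lambda .
\end{equation}

\emph{One of the two dimensions works.}
Let
\[
\Delta=j-\mu_j^2-\big(\mu_{s+1}^2-s\big)\lambda .
\]
Using~\eqref{eq:S} and $r+s=j$, we compute
\begin{align*}
(1+\lambda)\big(S+s\lambda-\mu_j^2\big)
&\ge(r+s)\lambda-\mu_j^2\lambda-\big(\mu_{s+1}^2-s\big)\lambda^2=\lambda\Delta,\\
(1+\lambda)\big(S+\mu_{s+1}^2\lambda-j\big)
&\ge\mu_j^2-j+\big(\mu_{s+1}^2+r-j\big)\lambda=-\Delta .
\end{align*}
At least one of $\lambda\Delta$ and $-\Delta$ is nonnegative. By~\eqref{eq:two}, this proves~\eqref{eq:goal}.
\end{proof}

\subsection{Arbitrary vectors}

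\begin{lemma}\label{lem:general}
For every sorted $x$ and every $0\le m\le n+1$, we have $\Psi_m(x)\ge h_m(x)$.
\end{lemma}

\begin{proof}
We again use induction on the length of $x$. If $x$ is $m$-flat, then $h_m(x)\le\mu_m\|x\|\le\Psi_m(x)$ by Cauchy--Schwarz and Lemma~\ref{lem:flat}. This includes the cases $m\le1$ and $\|x\|=0$.

Otherwise the vector $c^*=\mu_mx/\|x\|$ has $c^*_1>1$. It is the unique maximizer of $\langle\cdot,x\rangle$ on the ball of radius $\mu_m$. Let $c$ attain $h_m(x)$. By rearrangement we may assume that its entries are nonincreasing. We claim that $c_1=1$. If not, all entries of $c$ are less than $1$. A small step from $c$ towards $c^*$ would then stay feasible and strictly increase the inner product with $x$, which is a contradiction.

By Lemma~\ref{lem:mu}, the other entries of $c$ satisfy $\|c^{(1)}\|^2\le\mu_m^2-1\le\mu_{m-1}^2$. The induction hypothesis and~\eqref{eq:peel} now give
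\[
h_m(x)\le x_1+h_{m-1}\big(x^{(1)}\big)\le x_1+\Psi_{m-1}\big(x^{(1)}\big)\le\Psi_m(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Permute the coordinates so that $x$ is sorted; this does not change $h_k(x)$. The recursion~\eqref{eq:dp} produces a $k$-realizable vector $c$, together with a sampler, and $\langle c,x\rangle=\Psi_k(x)\ge h_k(x)$ by Lemma~\ref{lem:general}. The vector $c$ is determined by the permutation and the sequence of maximizing indices. So the set $C$ of all vectors that arise in this way is finite.
\end{proof}

\section{A little Grothendieck inequality for Ky Fan norms}\label{sec:kyfan}

The classical little Grothendieck inequality can be stated as a change of density: after the points are reweighted, the largest eigenvalue of their second moment matrix is at most $(\pi/2)\opt_1^2$. Our result extends this to the sum of the $k$ largest eigenvalues, with the best constant for each $k$. Write $\|M\|_{(k)}$ for this sum, which is the Ky Fan $k$-norm of the positive semidefinite matrix $M$.

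\begin{corollary}\label{cor:kyfan}
For all $a_1,\dots,a_N\in\R^n$ and $1\le k\le n$,
\[
\opt_{k,2}^2\;\le\;\inf_w\Big\|\sum_{i=1}^N\frac{a_ia_i^\T}{w_i}\Big\|_{(k)}\;\le\;\frac{k}{\mu_k^2}\,\opt_{k,2}^2 ,
\]
where $w$ ranges over the probability vectors with positive entries. For each $k$, the constant $k/\mu_k^2$ is the smallest that works for all $n$ and $N$.
\end{corollary}

\begin{proof}
For nonnegative numbers $t_i$ we have $(\sum_i\sqrt{t_i})^2=\inf_w\sum_it_i/w_i$. For positive semidefinite $M$, the maximum of $\Tr(PM)$ over the feasible set of $\sdp_k$ is $\|M\|_{(k)}$. The function $\sum_ia_i^\T Pa_i/w_i$ is linear in $P$ and convex in $w$, and $P$ ranges over a compact convex set. By the minimax theorem,
\[
\sdp_k^2=\max_P\,\inf_w\sum_i\frac{a_i^\T Pa_i}{w_i}=\inf_w\Big\|\sum_i\frac{a_ia_i^\T}{w_i}\Big\|_{(k)} .
\]
The claim now follows from Theorem~\ref{thm:main}(a) and Proposition~\ref{prop:tight} with $p=2$.
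\end{proof}

In other words, the optimum of $R_1$-PCA is certified, up to the factor $\gamma_k$, by running classical PCA on suitably reweighted data. By Theorem~\ref{thm:main}(b), no efficiently computable upper bound achieves a better constant unless $\mathrm P=\mathrm{NP}$.

\end{document}
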